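\documentclass[a4paper,12pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lip}{\operatorname{Lip}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Almost regular ideal triangulations of hyperbolic $3$-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

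\begin{abstract}
We prove that every cusped hyperbolic $3$-manifold has finite covers with geometric ideal triangulations in which almost every tetrahedron is almost regular. More generally, the tetrahedra can be made to imitate the Epstein--Penner triangulation of any other orientable cusped manifold. In every dimension $n\geq3$, all finite covers of sufficiently large girth of a given cusped manifold have geometric ideal triangulations.
\end{abstract}

\section{Introduction}

A hyperbolic manifold is \emph{cusped} if it is connected, complete, noncompact and of finite volume. A \emph{geometric ideal triangulation} divides it, face to face, into finitely many geodesic ideal simplices of positive volume. Ge \cite{Ge} recently proved that every cusped hyperbolic $3$-manifold has one. The next question is which tetrahedra can be used.

Thurston's first example, the figure-eight knot complement, is made of regular ideal tetrahedra, and every manifold with this property is commensurable with it. We show that every commensurability class comes arbitrarily close. Call an ideal tetrahedron \emph{$\varepsilon$-regular} if its dihedral angles differ from $\pi/3$ by less than $\varepsilon$.

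\begin{theorem}\label{main}
Let $M$ be a cusped hyperbolic $3$-manifold and let $\varepsilon>0$. Some finite cover of $M$ has a geometric ideal triangulation in which the proportion of tetrahedra that are not $\varepsilon$-regular is at most $\varepsilon$.
\end{theorem}

Thus the average volume of the tetrahedra approaches the largest possible value. The exceptional tetrahedra cannot be eliminated; see Proposition \ref{sharp}. Theorem \ref{main} is the figure-eight case of the following statement, in which no relation between $M$ and $N$ is assumed.

\begin{theorem}[Prescribed shapes]\label{main-2}
Let $M$ and $N$ be cusped hyperbolic $3$-manifolds, with $N$ orientable, and let $\mathcal D$ be an Epstein--Penner decomposition of $N$ whose cells are tetrahedra. For every $\varepsilon>0$, some finite cover of $M$ has a geometric ideal triangulation in which all tetrahedra, except for a proportion at most $\varepsilon$, have dihedral angles within $\varepsilon$ of those of a tetrahedron of $\mathcal D$.
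\end{theorem}

The main step is Theorem \ref{patch}, a version of the Epstein--Penner construction in which the size of a horoball varies slowly from place to place. It allows us to attach long, wide tubes to the horoballs of $M$. We arrange these tubes to imitate the horoball packing of $N$. There is then no global convex hull, and we construct the triangulation by making local convex hulls agree.

Theorem \ref{patch} holds in every dimension $n\geq3$ and gives a further result. Fix disjoint cusp neighborhoods in $M$. The \emph{girth} of a finite cover is the least length of an essential loop based outside the interiors of their preimages.

\begin{theorem}\label{main-3}
For every cusped hyperbolic $n$-manifold $M$, $n\geq3$, there is a number $L$ such that every finite cover of $M$ of girth at least $L$ has a geometric ideal triangulation.
\end{theorem}

\subsection*{Background and previous work}
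Epstein--Penner \cite{EP} decomposed cusped manifolds into convex ideal polyhedra. Luo--Schleimer--Tillmann \cite{LST} triangulated these polyhedra in a finite cover, chosen so that the vertices of each polyhedron belong to different cusps. Theorem \ref{main-3} needs no such separation and places no condition on the number of cusps of the cover. In dimension three, Futer--Hamilton--Hoffman \cite{FHH} found covers with infinitely many geometric triangulations, and Ge \cite{Ge} proved existence without covers. Ge uses height functions on the individual cells which agree across faces modulo affine functions. We also use local heights, but only ask that they give the same signs to linear dependences.

Theorem \ref{main} is a three-dimensional counterpart of the work of Kahn--Markovi\'c \cite{KM} on the Weil--Petersson form of the Ehrenpreis conjecture. They construct covers of punctured surfaces with ideal triangulations whose shears are small on average.

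Milnor--Thurston \cite{MT} introduced the asymptotic number of simplices needed to triangulate finite covers. Francaviglia--Frigerio--Martelli \cite{FFM} asked whether this number equals the simplicial volume for hyperbolic $3$-manifolds, and related the question to an Ehrenpreis problem. L\"oh--Pagliantini \cite{LP} and Frigerio--L\"oh--Pagliantini--Sauer \cite{FLPS} settled the analogue for integral singular cycles. From these papers we take the idea of using long Dehn fillings as models and transferring them to finite covers by ergodic theory. The simplices of a straightened cycle may overlap. In a geometric ideal triangulation, all four ends of every tetrahedron must reach cusps of $M$ without crossing any other tetrahedron. This is the difficulty addressed here.

Perturbing weights to improve a Delaunay triangulation goes back to Cheng--Dey--Edelsbrunner--Facello--Teng \cite{CDEFT}. Boissonnat--Dyer--Ghosh \cite{BDG,BDG2} used perturbations to reconcile local Delaunay triangulations, and also applied the Lov\'asz local lemma to Delaunay complexes. In our setting each parameter affects too many simplices to remove all near-degeneracies in this way. We instead confine them to clusters of bounded size.

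\subsection*{Organization of the paper}
Section \ref{prelim} fixes notation and states the results we quote. Section \ref{systems} introduces admissible systems of segments, and Section \ref{heights} turns them into triangulations and proves Theorem \ref{main-3}. Theorems \ref{main} and \ref{main-2} are proved in Section \ref{proof}. Section \ref{consequences} contains consequences.

\section{Horoballs and height functions}\label{prelim}

\subsection{The hyperboloid model}
Regard $\H^n$ as the upper sheet of $\langle x,x\rangle=-1$ in $\R^{n,1}$. A future light vector $v$ determines an ideal point, a Busemann function and a horoball,
\[
b_v(x)=\log(-\langle x,v\rangle),\qquad B_v=\{b_v\leq0\}.
\]
If $p$ is a light vector or a point different from $x$, let $\hat p$ be the unit tangent vector at $x$ pointing to $p$. Write $|p-q|_x=|\hat p-\hat q|$. We have
\begin{equation}\label{polar}
v=e^{b_v(x)}(x+\hat v),\qquad q=x\cosh t+\hat q\sinh t,\quad t=d(x,q).
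\end{equation}
Taking inner products gives
\begin{align}
-2\langle u,v\rangle&=e^{b_u(x)+b_v(x)}|u-v|_x^2,\label{angle}\\
e^{b_v(q)-b_v(x)}&=e^{-t}+\tfrac12|v-q|_x^2\sinh t.\label{busemann}
\end{align}
If $B_u$ and $B_v$ are disjoint, then $-\langle u,v\rangle\geq2$, so
\begin{equation}\label{disjoint}
|u-v|_x\geq2e^{-(b_u(x)+b_v(x))/2}.
\end{equation}

Each side of a triangle, with finite or ideal vertices, lies within distance $1$ of the other two. By induction, for any $x$, an ideal $n$-simplex lies within distance $n$ of the union of the rays from $x$ to its vertices.

\subsection{Decorations and heights}
Let $M=\Gamma\backslash\H^n$ be cusped. A \emph{decoration} is a $\Gamma$-invariant set $\V$ of light vectors, one for each parabolic fixed point, whose horoballs are disjoint. Put
\[
b=\min_{v\in\V}b_v,\qquad D=\max b<\infty.
\]
The sets $\{b\geq-t\}$ are compact modulo $\Gamma$. The girth of $M'=\Gamma'\backslash\H^n$ is the minimum of $d(x,\gamma x)$ over $b(x)\geq0$ and $1\ne\gamma\in\Gamma'$. By residual finiteness, every finite cover has further finite covers of arbitrarily large girth.

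Let $A\subset\V$ be finite and let $g:A\to(0,\infty)$ be a \emph{height function}. A linear function $\lambda$ \emph{supports} $(A,g)$ if $\lambda\geq g$ on $A$ and the \emph{contact set} $\{v\in A:\lambda(v)=g(v)\}$ is nonempty. It is \emph{centered at} $y\in\H^n$ if it is a positive multiple of $-\langle y,\cdot\rangle$. For each $y$ there is exactly one supporting function centered at $y$, and its contact set consists of the minimizers of $b_v(y)-\log g(v)$.

A \emph{circuit} is a minimal linearly dependent set $Z\subset\V$. It has between $4$ and $n+2$ elements. Fix its relation $\sum_{v\in Z}a_vv=0$, which is unique up to scale, and put
\[
\Delta_Z(g)=\sum_{v\in Z}a_vg(v).
\]
If $\Delta_Z(g)\neq0$ for all circuits in $A$, then every contact set is linearly independent.

\subsection{Three probabilistic tools}
The first is the Lov\'asz local lemma \cite[Chapter 5]{AS}.

\begin{lemma}\label{LLL}
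Consider finitely many events, each determined by some members of a family of independent random variables. Suppose each event has probability at most $p$ and shares variables with at most $m$ others. If $ep(m+1)\leq1$, then with positive probability none occurs.
\end{lemma}

A group has \emph{property MD} if its probability-preserving actions are weak limits of actions factoring through finite groups. Free groups have this property \cite{Bowen,Kechris}. So do extensions of $\mathbb Z$ by finitely generated free normal subgroups, by Bowen--Tucker-Drob \cite[Theorem 1.4]{BTD}. Applied to shift actions, this says the following.

\begin{theorem}[\cite{Bowen,Kechris,BTD}]\label{MD}
Let $\Gamma$ be the fundamental group of a cusped hyperbolic $3$-manifold fibering over the circle, and let $\Sigma$ be a free $\Gamma$-set with finitely many orbits. Every invariant probability measure on $\{0,1\}^\Sigma$ is a weak-$*$ limit of invariant probability measures with finite support.
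\end{theorem}

Every cusped hyperbolic $3$-manifold has a fibered finite cover, by Wise \cite{Wise} and Agol \cite{Agol}.

Finally, let $\mu$ denote both normalized volume on $M$ and the Liouville probability measure on $T^1M$.

\begin{lemma}\label{hitting}
There is $C=C(M)$ such that, for every Borel set $U\subset M$ of positive volume, the vectors whose geodesics avoid $U$ during $[0,T]$ have measure at most $C/(T\mu(U))$.
\end{lemma}

\begin{proof}
The Laplacian of $M$ has a spectral gap. Hence averaging over spheres of radius $t$ has norm at most $Ce^{-ct}$ on the functions of mean zero in $L^2(M)$. The proportion of $[0,T]$ spent in $U$ therefore has mean $\mu(U)$ and variance at most $C\mu(U)/T$. Apply Chebyshev's inequality.
\end{proof}

\section{Admissible systems of segments}\label{systems}

In this section and the next, fix a decorated cusped $n$-manifold $M$, with $n\geq3$, and a number $0<\kappa<1$. Let $R$ be large and let $M'=\Gamma'\backslash\H^n$ be a finite cover.

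\begin{definition}
An \emph{$R$-admissible system} on $M'$ is a $\Gamma'$-invariant family $\I$, possibly empty, of compact oriented geodesic segments in $\H^n$ such that:
\begin{enumerate}
\item[(S1)] distinct segments are at distance at least $2R-1$;
\item[(S2)] each segment has length at most $e^{3R}$ and lies in $\{b\geq-R/2-1\}$;
\item[(S3)] the terminal point of each segment lies in $\{b\leq-R/2+1\}$.
\end{enumerate}
The \emph{target} $v(I)\in\V$ of a segment $I$ is the vector whose horoball contains its terminal point.
\end{definition}

We think of the $R$-neighborhood of $I$ as part of the horoball of its target. Accordingly, define
\[
\beta_I=d(\cdot,I)-R,\qquad
\beta_v=\min\Bigl(b_v,\min_{v(I)=v}\beta_I\Bigr),\qquad
\beta=\min_v\beta_v,
\]
and, for $L\geq0$,
\[
S_L(x)=\{v\in\V:\beta_v(x)\leq\beta(x)+L\},\qquad J_L=\{\beta\geq-L\}.
\]
These functions are $1$-Lipschitz, and $\beta\leq b\leq D$. In particular,
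\begin{equation}\label{nest}
S_L(y)\subset S_{L+2d(x,y)}(x).
\end{equation}

\begin{theorem}[Variable decorations]\label{patch}
There is $R_0$, depending only on $M$, $\V$ and $\kappa$, with the following property. Let $R\geq R_0$, let $M'$ have girth at least $e^{4R}$, and let $\I$ be an $R$-admissible system on $M'$. Then $M'$ has a geometric ideal triangulation such that the vertex set of each lifted simplex is contained in $S_\kappa(y)$ for some $y\in\H^n$.
\end{theorem}

This section contains the geometric estimates for the proof. The letter $C$ denotes constants that depend only on $M$, $\V$, $\kappa$ and the parameter $L$ in use. We always take $R$ large in terms of the same data. Nothing depends on $M'$ or $\I$. Put
\[
\eta=e^{-R/4},\qquad w_v=b_v-\beta_v.
\]
We say that $v$ has \emph{cusp type} at $x$ if $\beta_v(x)=b_v(x)$, and \emph{segment type} if $\beta_v(x)=\beta_I(x)$ for a segment $I$ with target $v$. It may have both types.

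\begin{lemma}\label{packing}
\begin{enumerate}
\item[(a)] For $t\geq0$, at most $\nu(t)$ of the functions $b_v$, $\beta_I$ are at most $t$ at a given point, where $\nu(t)$ depends only on $n$ and $t$.\item[(b)] If $|S_L(x)|\geq3$, then $x\in J_{L+1}$.
\item[(c)] The set $J_1$ is nonempty, and each $J_L$ is compact modulo $\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The horoballs are pairwise disjoint. By (S1), so are the open sets $\{\beta_I<-1/2\}$. If one of the functions is at most $t$ at $x$, its set contains a unit ball centered within $t+2$ of $x$. This proves (a).

Among three members of $S_L(x)$, two have a common type. For these, disjointness gives $\beta_u(x)+\beta_v(x)\geq-1$, which proves (b).

A horosphere $\partial B_v$ is connected and unbounded, so the disjoint bounded open sets $\{\beta_I<-1/2\}$ do not cover it. Hence it meets $J_1$. Finally, $J_L$ is a closed subset of $\{b\geq-L\}$.
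\end{proof}

Two members of $S_L(x)$ may be seen from $x$ in almost the same direction. The next lemma shows that their weights $w_v$ vary slowly even in comparison with this angle. Write $\Lip_x$ for the pointwise Lipschitz constant at $x$.

\begin{lemma}\label{directions}
Let $x\in J_L$ and $v\in S_L(x)$.
\begin{enumerate}
\item[(a)] If $\beta_v(x)=\beta_I(x)$ with $v(I)=v$, and $q$ is the point of $I$ nearest to $x$, then $|v-q|_x\leq Ce^{-R/2}$. In all cases, $\Lip_xw_v\leq Ce^{-R/2}$.
\item[(b)] For every $u\in S_L(x)\setminus\{v\}$,
\[
|u-v|_x\geq e^{-3R/4}/C,\qquad \Lip_xw_v\leq C\eta\,|u-v|_x.
\]
If $u$ and $v$ have a common type, then $|u-v|_x\geq1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ and $q$ be as in (a), and put $s=|v-q|_x$ and $t=d(x,q)$. Then $|t-R|\leq C$ and $b_v(x)\geq-L$. We prove that $s\leq Ce^{-R/2}$, and that every $u\in S_L(x)\setminus\{v\}$ of cusp type satisfies
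\begin{equation}\label{mixed}
|u-v|_x\geq e^{-3R/4}/C,\qquad s\leq C\eta\,|u-v|_x.
\end{equation}
Note that $b_u(x)\leq D+L$ for such $u$.

Suppose first that $b_v(q)\leq0$. By \eqref{busemann} and \eqref{disjoint},
\[
s\leq Ce^{-R/2}e^{-b_v(x)/2},\qquad |u-v|_x\geq e^{-b_v(x)/2}/C.
\]
Since $-L\leq b_v(x)\leq t$, the assertions follow.

Now suppose that $b_v(q)>0$. The terminal point $a$ of $I$ satisfies $b_v(a)<b_v(q)$ and $d(q,a)\geq R/2-1$. Thus \eqref{busemann}, based at $q$, gives $|v-a|_q\leq0.4$. Since $q$ is nearest to $x$, we have $|x-a|_q\geq\sqrt2$, and hence $|v-x|_q\geq1$. Applying \eqref{busemann} at $q$ and then at $x$ gives
\[
e^{b_v(x)-b_v(q)}\geq\tfrac12\sinh t,\qquad s\leq2/\sinh t\leq Ce^{-R}.
\]
On the other hand, $b_u(q)\geq-R/2-1$ by (S2). Therefore
\[
e^{-t}+\tfrac12|u-q|_x^2\sinh t\geq e^{-R/2}/C,
\]
so $|u-q|_x\geq e^{-3R/4}/C$. This proves \eqref{mixed}.

The gradient of $b_v-\beta_I$ at $x$ is $\hat q-\hat v$. Thus $\Lip_xw_v$ is at most the largest $s$ among the segments realizing $\beta_v(x)$, and is zero if there are none. This proves (a).

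If $u$ and $v$ both have cusp type, then $|u-v|_x\geq1/C$ by \eqref{disjoint}. If both have segment type, let $q,q'$ be the nearest points of the two segments, at distances $t,t'$. By (S1) and \eqref{polar},
\[
\cosh(2R-1)\leq\cosh d(q,q')=\cosh(t-t')+\tfrac12|q-q'|_x^2\sinh t\sinh t'.
\]
Hence $|q-q'|_x\geq1/C$, and (a) gives $|u-v|_x\geq1/C$. These two cases and \eqref{mixed} prove (b).
\end{proof}

\begin{lemma}\label{locality}
\begin{enumerate}
\item[(a)] If $v\in S_L(x)$ and $x'\in J_L$ is within distance $L$ of the ray $[x,v)$, then $d(x,x')\leq C$.
\item[(b)] If $|S_L(x)\cap S_L(x')|\geq3$, then $d(x,x')\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in[x,v)$ be at distance $t$ from $x$. We claim that
\[
\beta(y)\leq\max(D+L+4-t,\ 3-R/2).
\]
This is clear if $v$ has cusp type at $x$. Otherwise let $I$ realize $\beta_v(x)$, with nearest point $q$ and terminal point $a$. The point $y$ is within distance $2$ of $[x,q]\cup[q,a]\cup[a,v)$. Along the first piece $\beta_I$ decreases at unit rate, and on the other two $\beta\leq1-R/2$. This proves the claim. If $d(y,x')\leq L$, then $\beta(y)\geq-2L$, so $t\leq C$ for large $R$. This is (a).

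For (b), Lemma \ref{packing} gives $x'\in J_{L+1}$. Two of the common elements, say $u$ and $v$, have a common type at $x'$. Hence $|u-v|_{x'}\geq1/C$. It follows that $x'$ is within distance $C$ of the geodesic from $u$ to $v$, and thus within $C+1$ of $[x,u)\cup[x,v)$. Apply (a) with a larger $L$.
\end{proof}

Let $p_v:\H^n\to\partial B_v$ be the projection along geodesics ending at $v$. We give $\partial B_v$ its Euclidean metric.

\begin{lemma}\label{influence}
Let $U\subset\partial B_v$ be a ball of radius $2e^R$. A $1$-separated subset of $J_L$ has at most $Ce^{(2n+1)R}$ points $x$ with $v\in S_L(x)$ and $p_v(x)\in U$.
\end{lemma}

\begin{proof}
Use the upper half-space with $v$ at infinity and $\partial B_v$ at height $1$. The points where $v$ has cusp type lie over or under $U$, at heights between $1/C$ and $C$. There are at most $Ce^{(n-1)R}$ of them.

Every other point is within $R+C$ of a segment $I$ with target $v$. By (S2), each segment accounts for at most $Ce^{3R}e^{(n-1)R}$ points. Moreover $I$ stays below height $e^{R/2+1}$, so its horizontal extent is at most $2e^{R/2+1}$. Its $(R+C)$-neighborhood therefore has horizontal extent at most $Ce^{3R/2}$. Thus the terminal points of the relevant segments lie over a ball of radius $Ce^{3R/2}$. They are $1$-separated, with heights between $e^{R/2-1}$ and $e^{R/2+1}$, so there are at most $Ce^{(n-1)R}$ of them. Multiplying the two bounds proves the lemma.
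\end{proof}

\section{Compatible local heights}\label{heights}

Assume the hypotheses of Theorem \ref{patch}. Choose a constant $K\geq n(D+5)$ for which both parts of Lemma \ref{locality} hold with $L=n$, and put $r=2K+3$. Let $\X\subset J_2$ be $\Gamma'$-invariant, $1$-separated and $1$-dense in $J_2$. Such a set exists because the girth is large. It is nonempty and finite modulo $\Gamma'$.

Two points of $\X$ are \emph{adjacent} if their distance is at most $2r$. For $x\in\X$ put
\[
A(x)=S_{2r+1}(x).
\]
This set has at most $C$ elements. By \eqref{nest}, it contains $S_1(y)$ for every $y$ in the open ball $B(x,r)$.

\begin{proposition}\label{compatible}
For large $R$ there is a $\Gamma'$-equivariant family of height functions $g_x:A(x)\to(0,\infty)$, $x\in\X$, such that:
\begin{enumerate}
\item[(H1)] $|\log g_x(v)-w_v(y)|\leq\kappa/2$ for $v\in A(x)$ and $y\in B(x,r)$;
\item[(H2)] $\Delta_Z(g_x)\neq0$ for every circuit $Z\subset A(x)$;
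\item[(H3)] if $x$ and $x'$ are adjacent, then $\Delta_Z(g_x)$ and $\Delta_Z(g_{x'})$ have the same sign for every circuit $Z\subset A(x)\cap A(x')$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: random heights.}
On the horospheres $\partial B_v$, choose $\Gamma'$-invariantly a set of \emph{sites} that is $e^R$-separated and $e^R$-dense in each horosphere. Normalize the functions $\max(2e^R-|\cdot-z|,0)$ to obtain a partition of unity $(\phi_z)$ on each horosphere. Each $\phi_z$ is $Ce^{-R}$-Lipschitz. At any point, at most $C$ of them are nonzero, so one is at least $1/C$.

To each $\Gamma'$-orbit of sites assign an independent variable $t_z$, uniform on $[0,\kappa/4]$. For $y\in\H^n$ define
\[
\zeta_v(y)=\sum_{z\in\partial B_v}t_z\,\phi_z(p_v(y)),\qquad
h_y(v)=\exp\bigl(w_v(y)+\zeta_v(y)\bigr).
\]

If $y\in J_L$ and $v\in S_L(y)$, then (S2) and (S3) give $|b_v(y)|\leq e^{3R}+R+C$. Hence the sites occurring in $h_y(v)$ lie within $2e^{3R}$ of $y$. Since the girth is at least $e^{4R}$, we obtain the following for each fixed $L$ and large $R$.
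\begin{quote}
$(*)$ If $y,y'\in J_L$, $d(y,y')\leq L$, and $v\in S_L(y)$, $v'\in S_L(y')$ are distinct, then $h_y(v)$ and $h_{y'}(v')$ depend on disjoint sets of variables.
\end{quote}

\emph{Step 2: variation of a circuit.}
Let $x\in\X$ and $d(x,y)\leq L$. At each point $y'\in[x,y]$ we have $y'\in J_{L+2}$ and $A(x)\subset S_{2r+1+2L}(y')$. By \eqref{angle}, $|u-v|_{y'}\leq e^L|u-v|_x$. Also $\Lip_{y'}\zeta_v\leq Ce^{-R}$, because $b_v(y')\geq-L-2$. Integrating Lemma \ref{directions} along $[x,y]$ gives
\begin{equation}\label{slow}
\Bigl|\log\frac{h_y(v)}{h_x(v)}\Bigr|\leq C\eta,
\qquad
\Bigl|\log\frac{h_y(v)}{h_x(v)}\Bigr|\leq C\eta\,|u-v|_x
\end{equation}
for $v\in A(x)$ and $u\in A(x)\setminus\{v\}$.

Let $Z=\{v_1,v_2,\ldots\}\subset A(x)$ be a circuit. Put $c_i=a_{v_i}e^{b_{v_i}(x)}$, numbered so that $|c_1|\geq|c_2|\geq\cdots$. Call $v_1,v_2,v_3$ the \emph{heavy} elements of $Z$ at $x$, and put $m_Z(x)=|c_3|$. By \eqref{polar}, $\sum c_i=0$ and $\sum c_i\hat v_i=0$. Hence $\sum c_i(\hat v_i-\hat v_2)=0$, and
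\[
|c_1|\,|v_1-v_2|_x\leq2n\,m_Z(x).
\]
The ratio of $a_{v_i}h_x(v_i)$ to $c_i$ is $\exp(\zeta_{v_i}(x)-\beta_{v_i}(x))$, which lies between $1/C$ and $C$. Use the second estimate of \eqref{slow} for the pair $v_1,v_2$, and the first for the other elements. We obtain
\begin{equation}\label{variation}
|\Delta_Z(h_y)-\Delta_Z(h_x)|\leq C\eta\,m_Z(x).
\end{equation}

\emph{Step 3: bad points form small clusters.}
Call $x\in\X$ \emph{bad} if some circuit $Z\subset A(x)$ satisfies
\begin{equation}\label{bad}
|\Delta_Z(h_x)|\leq\eta^{1/2}m_Z(x).
\end{equation}
By Lemma \ref{locality}(b), there is a constant $C_1$ such that a given triple lies in $A(x)$ for at most $C_1$ points $x\in\X$. Fix integers
\[
s=8(2n+2),\qquad k>C_1\bigl((n+2)s\bigr)^3.
\]
They do not depend on $R$. Let $Y\subset\X$ have $k$ points and be connected under adjacency. We claim that
\begin{equation}\label{probability}
\mathbb P(\text{all points of $Y$ are bad})\leq C\eta^{s/2}=Ce^{-(2n+2)R}.
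\end{equation}

There are at most $C$ ways to choose a circuit $Z_x\subset A(x)$ for every $x\in Y$. Fix one choice. We select $x_1,\ldots,x_s\in Y$ successively, so that $Z_{x_i}$ has a heavy element $u_i$ lying in none of the earlier circuits $Z_{x_j}$. This is possible by the choice of $k$. Indeed, the earlier circuits contain at most $(n+2)s$ elements, so fewer than $k$ points of $Y$ have all three heavy elements among them.

Choose a site $z_i\in\partial B_{u_i}$ with $\phi_{z_i}(p_{u_i}(x_i))\geq1/C$. By $(*)$, the variable $t_{z_i}$ does not occur in $\Delta_{Z_{x_j}}(h_{x_j})$ for $j<i$, and occurs in only one term of $\Delta_{Z_{x_i}}(h_{x_i})$. Since $u_i$ is heavy, the derivative of that term with respect to $t_{z_i}$ has constant sign and absolute value at least $m_{Z_{x_i}}(x_i)/C$. Given all other variables, \eqref{bad} therefore holds for $x_i$ and $Z_{x_i}$ with probability at most $C\eta^{1/2}$. Integrating out $t_{z_s},\ldots,t_{z_1}$ in this order proves \eqref{probability}.

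There are finitely many such events, one for each $\Gamma'$-orbit of sets $Y$. Each depends on at most $C$ variables. By Lemma \ref{influence} and the bounded degree of the adjacency graph, each variable occurs in at most $Ce^{(2n+1)R}$ events. For large $R$, Lemma \ref{LLL} shows that with positive probability none occurs.

Almost surely, we also have $\Delta_Z(h_{x'})\neq0$ whenever $x,x'\in\X$, $d(x,x')\leq2rk$ and $Z\subset A(x)$. Indeed, by $(*)$ this quantity is strictly monotone in one of the variables. Fix an outcome with both properties.

\emph{Step 4: freezing the heights on each cluster.}
Every connected component of the set of bad points now has fewer than $k$ elements. Its stabilizer is finite, hence trivial. Choose a base point in each component, equivariantly. Put $g_x=h_x$ if $x$ is not bad. If $x$ is bad, put $g_x=h_{x_0}$, where $x_0$ is the base point of its component. Then $d(x,x_0)\leq2rk$.

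Property (H1) follows from \eqref{slow} and $0\leq\zeta_v\leq\kappa/4$. Property (H2) was arranged in Step 3. For (H3), two adjacent bad points use the same heights. If one of the two points, say $x$, is not bad, then $|\Delta_Z(h_x)|>\eta^{1/2}m_Z(x)$. By \eqref{variation}, both $\Delta_Z(g_x)$ and $\Delta_Z(g_{x'})$ have the sign of $\Delta_Z(h_x)$ when $R$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{patch}}
For $\tau\subset\V$ with $|\tau|\geq3$, put
\[
W(\tau)=\{y:\tau\subset S_1(y)\}.
\]
This is a compact subset of $J_2$ of diameter at most $K$. Call $x\in\X$ a \emph{chart} for $\tau$ if $\varnothing\ne W(\tau)\subset B(x,r)$. If $W(\tau)$ is nonempty, then a chart exists, and any two charts are adjacent.

By (H1), $b_v(y)-\log g_x(v)$ is within $\kappa/2$ of $\beta_v(y)$. This has two consequences.
\begin{enumerate}
\item[(C1)] Suppose $A\supset S_1(y)$ and $|\log g(v)-w_v(y)|\leq\kappa/2$ on $A$. Then the supporting function of $(A,g)$ centered at $y$ has contact set in $S_\kappa(y)$.
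\item[(C2)] Let $g_t$ and $\lambda_t$ depend continuously on $t$ in an interval, with $\lambda_t$ supporting $(A,g_t)$ and having $\tau$ in its contact set. Suppose the hypotheses of (C1) hold for all $t$ and all $y$ in a neighborhood of $W(\tau)$. If one $\lambda_t$ is centered in $W(\tau)$, then all are.
\end{enumerate}
For (C2), the set of such $t$ is closed because $W(\tau)$ is compact and $\lambda_t\neq0$. It is open because a nearby linear function is centered at a nearby point, and this point lies in $W(\tau)$ by (C1).

Call a set $\sigma$ of $n+1$ elements \emph{selected} if, for some chart $x$ for $\sigma$, it is the contact set of a supporting function of $(A(x),g_x)$ centered in $W(\sigma)$. By (H2), $\sigma$ is a basis of $\R^{n,1}$ and spans a nondegenerate ideal simplex. By (C1), $\sigma\subset S_\kappa(y)$, where $y$ is the center. The selected simplices form finitely many $\Gamma'$-orbits. Their vertices are cusps, so they are locally finite in $\H^n$. We show that they triangulate $\H^n$.

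\emph{Selection does not depend on the chart.}
Suppose $\sigma$ is selected in $x$, and let $x'$ be another chart for $\sigma$. On $A=A(x)\cap A(x')$ put $g_t=(1-t)g_x+tg_{x'}$. Let $\lambda_t$ be the linear function equal to $g_t$ on $\sigma$. For $u\in A\setminus\sigma$, the number $\lambda_t(u)-g_t(u)$ is a fixed multiple of $\Delta_Z(g_t)$, where $Z$ is the circuit in $\sigma\cup\{u\}$. By (H3), it stays positive for $0\leq t\leq1$. By (C2), $\lambda_1$ is centered at some $y\in W(\sigma)$. By (C1), the minimizers of $b_v(y)-\log g_{x'}(v)$ over $A(x')$ lie in $S_1(y)\subset A$. They therefore form the set $\sigma$, as required.

\emph{Each facet lies in exactly two selected simplices, on opposite sides.}
Let $\tau$ be a facet of a selected $\sigma$, and let $x$ be a chart for $\tau$. It is a chart for every selected simplex containing $\tau$. The supporting functions of $(A(x),g_x)$ whose contact sets contain $\tau$ form a closed interval in a line. This interval is not a single point, since the function belonging to $\sigma$ has only one further contact. By (C2), all its members are centered in $W(\tau)$, so it is compact.

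By (H2), no other vector in the span of $\tau$ is a contact. Thus the interior points of the interval have contact set $\tau$, and each endpoint has exactly one further contact. These two vectors impose opposite bounds on the parameter, so they lie on opposite sides of the span of $\tau$. By (C1), the two endpoints give selected simplices, and there are no others containing $\tau$.

By local finiteness, the number of selected simplices containing a generic point is unchanged on crossing a facet. It is therefore a constant $m$.

\emph{We have $m\geq1$.}
Fix $x\in\X$ and put $f(y)=\min_{v\in A(x)}(b_v(y)-\log g_x(v))$. Then $f(x)\geq-3$, and $f\leq D+1$ on $B(x,r)$. Starting at $x$, we move so as to increase the number of minimizers. While there are at most $n$, their equalities define a totally geodesic subspace of positive dimension. Follow a geodesic in it along which their common value does not initially decrease. After time $t$, this value has increased by at least $\log\cosh t$. Hence a new minimizer appears within time $D+5$.

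After at most $n$ steps we reach $n+1$ minimizers, at distance at most $K$ from $x$. The point $x$ is a chart for this set, which is therefore selected.

\emph{We have $m\leq1$.}
Take a generic point $x'\in B(x,1)\subset J_3$. Suppose it lies in a selected simplex $\sigma$, with center $y$. Then $x'$ is within distance $n$ of a ray $[y,v)$ with $v\in\sigma$. Lemma \ref{locality}(a) gives $d(x',y)\leq K$, so $x$ is a chart for $\sigma$. Thus all selected simplices containing $x'$ come from supporting functions of the single pair $(A(x),g_x)$. The difference of two such functions is nonpositive on the first simplex and nonnegative on the second. Hence distinct simplices among them have disjoint interiors.

So $m=1$, and the selected simplices tile $\H^n$ facet to facet. The simplices containing a given point are connected through facets containing that point, so they share the smallest face containing it. The tiling is therefore face to face. Since $\Gamma'$ is torsion-free, no simplex or face has a nontrivial stabilizer. The quotient is the required triangulation of $M'$.\qed

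\subsection{Proof of Theorem \ref{main-3}}
Apply Theorem \ref{patch} with $\kappa=1/2$, $R=R_0$ and $\I=\varnothing$, and take $L=e^{4R_0}$.\qed

\section{Proof of Theorems \ref{main} and \ref{main-2}}\label{proof}

The Epstein--Penner decomposition of the figure-eight knot complement consists of two regular ideal tetrahedra. It therefore suffices to prove Theorem \ref{main-2}. Passing to a finite cover, assume that $M=\Gamma\backslash\H^3$ is orientable and fibered. Let $G=\mathrm{PSL}_2(\mathbb C)$.

\subsection{A model packing by tubes}
Shrink the cusp neighborhoods defining $\mathcal D$ by a common amount so that they are disjoint, and lift them to $\H^3$. Choose $E\geq1$ such that every point is within $E-1$ of one of these horoballs.

The Voronoi diagram of the horoballs is dual to $\mathcal D$. Hence each Voronoi vertex has exactly four nearest horoballs, and their centers span a lifted tetrahedron of $\mathcal D$. Call four unit vectors at a point \emph{$\delta$-standard} if, after an isometry, they are within $\delta$ of the four directions from a Voronoi vertex to these centers. There are finitely many orbits of Voronoi vertices. We can thus fix $\delta>0$ such that four $3\delta$-standard directions point to the vertices of a tetrahedron with angles within $\varepsilon$ of those of a tetrahedron of $\mathcal D$.

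\begin{lemma}\label{model}
There is $0<\kappa<1/4$ such that, for arbitrarily large $R$, there are a cocompact lattice $\Lambda<G$ and a $\Lambda$-invariant family $\LL$ of oriented geodesic lines with the following properties:
\begin{enumerate}
\item[(a)] distinct lines are at distance at least $2R$;
\item[(b)] every point is within $R+E$ of a line;
\item[(c)] if four lines are within $d(y,\LL)+2\kappa$ of a point $y$, then the directions from $y$ to their nearest points are $\delta$-standard.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, we can choose $\kappa$ so that the analogue of (c) holds for the horoballs of $N$, with $3\kappa$ and $\delta/2$ in place of $2\kappa$ and $\delta$.

Fill all cusps of $N$ along slopes whose lengths on the chosen cross-sections tend to infinity, with ratios tending to $1$. Let $\Lambda_j\backslash\H^3$ be the resulting closed manifolds, and let $\LL_j$ consist of the lifts of the oriented core geodesics. Define $R_j$ by setting $2\pi\sinh R_j$ equal to the length of one of the slopes.

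By Thurston's Dehn filling theorem, the filled manifolds converge geometrically to $N$, and the tubes of radius $R_j$ about the cores converge to the cusp neighborhoods; see \cite{Thurston} and \cite[Chapter E]{BP}. Explicitly, for large $j$ the tubes of radius $R_j-1$ about $\LL_j$ are disjoint, and the $\Lambda_j$-translates of a fixed compact set cover the complement of their interiors. On this compact set, those functions $d(\cdot,\ell)-R_j$, $\ell\in\LL_j$, that stay bounded converge in $C^1$ to the Busemann functions of the horoballs, one to each.

It follows that distinct lines are at distance at least $2R_j-o(1)$. Thus (a) holds with $R=R_j-o(1)$. For large $j$, (b) and (c) follow from the corresponding properties of the horoballs.
\end{proof}

\subsection{Leading the tubes into the cusps}
Let $\theta>0$, to be specified at the end in terms of $\varepsilon$ and $E$. Choose the decoration of $M$ so small that
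\begin{equation}\label{smallcusp}
\mu\{b\leq E+3\}\leq\theta.
\end{equation}
This fixes $D$. Then let $R$, $\Lambda$ and $\LL$ be as in Lemma \ref{model}, with $R$ large.

Call $x$ \emph{typical} for a family $\I$ of segments if every $y\in B(x,1)$ has these two properties:
\begin{itemize}
\item $d(y,\I)\leq R+E+1$;
\item for any four segments within $d(y,\I)+\kappa$ of $y$, the directions from $y$ to their nearest points are $2\delta$-standard.
\end{itemize}

\begin{proposition}\label{transfer}
For every $\theta'>0$ and all sufficiently large such $R$, some finite cover of $M$ carries an $R$-admissible system whose atypical points have relative volume less than $\theta'$.
\end{proposition}

\begin{proof}
We first construct an invariant random system. Choose $g\Lambda\in G/\Lambda$ according to the invariant probability measure, and consider the lines $g\LL$. Let $\Omega=\{b>-R/2\}$. For each line $\ell$, take the components of $\ell\cap\Omega$ with length in $[3R,e^{2R}]$. Remove the initial part of length $2R$ from each, and take closures. We call the results \emph{pieces}. Distinct pieces are at distance at least $2R$, and each ends on $\{b=-R/2\}$.

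Fix a locally finite $\Gamma$-invariant set $Q\subset\H^3$ and an equivariant Borel map $\H^3\to Q$ moving points by at most $\kappa/4$. Apply this map to the endpoints of the pieces and join the images by geodesics. The resulting family $\I_g$ satisfies (S1)--(S3), and $\I_{\gamma g}=\gamma\I_g$ for $\gamma\in\Gamma$.

Call a vector in $T^1M$ \emph{exceptional} if its geodesic leaves the image of $\Omega$ during $[-3R,3R]$, or stays there throughout $[0,e^{2R}/2]$, or stays there throughout $[-e^{2R}/2,0]$. For $t\geq0$, the measure $\mu\{b\leq-t\}$ is a constant multiple of $e^{-2t}$. By invariance of $\mu$ and Lemma \ref{hitting}, the exceptional vectors have measure at most $CRe^{-R}$.

Choose $x$ uniformly in a fundamental domain of $\Gamma$, independently of $g$. For each line of $g\LL$ within $R+E+2$ of $x$, take its tangent vector at the point nearest to $x$. The number of these lines is bounded independently of $R$, by the argument of Lemma \ref{packing}(a). The expected counting measure of their vectors in $T^1M$ is a multiple of $\mu$. Indeed, when $x$ ranges over all of $\H^3$, the same construction gives a $G$-invariant measure on $T^1\H^3$. Hence, with probability at least $1-CRe^{-R}$, none of these vectors is exceptional.

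In that case $x$ is typical for $\I_g$. To see this, let $y\in B(x,1)$. On each line within $R+E+1$ of $y$, the point nearest to $y$ lies in a piece. All other pieces on that line are at distance at least $2R$ from $y$. In particular,
\[
d(y,\I_g)\leq d(y,g\LL)+\kappa/4\leq R+E+1.
\]
Four segments within $d(y,\I_g)+\kappa$ of $y$ therefore come from four distinct lines within $d(y,g\LL)+2\kappa$ of $y$. The nearest point of each segment is at bounded distance from the nearest point of its line. By Lemma \ref{model}(a), these lines are at distance at least $R-1$ from $y$. So the corresponding directions differ by $O(e^{-R})$, and Lemma \ref{model}(c) applies.

It remains to make the system periodic. Let $\Sigma$ be the set of oriented segments with endpoints in $Q$ that satisfy (S2) and (S3). It is a locally finite free $\Gamma$-set with finitely many orbits. For $\I\subset\Sigma$, obtain $\I^\circ$ by deleting every segment at distance less than $2R-1$ from another member of $\I$. Note that $\I_g^\circ=\I_g$. Let $F(\I)$ be the relative volume of the points in the fundamental domain that are atypical for $\I^\circ$. Whether a given point is typical depends on only finitely many coordinates of $\I\in\{0,1\}^\Sigma$. Thus $F$ is continuous, by dominated convergence.

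For large $R$, the expectation of $F(\I_g)$ is less than $\theta'$. By Theorem \ref{MD}, the average of $F$ over some finite orbit $\Gamma\I$ is also less than $\theta'$. Let $\Gamma'$ be the stabilizer of $\I$. Then $\I^\circ$ is $R$-admissible on $\Gamma'\backslash\H^3$, and this average is the relative volume of its atypical points.
\end{proof}

\subsection{Counting the tetrahedra}
Take $R\geq R_0$ and a system $\I$ given by Proposition \ref{transfer}. Pass to a further finite cover $M'$ of girth at least $e^{4R}$, and apply Theorem \ref{patch}. For each lifted tetrahedron $\sigma$, choose equivariantly a point $y_\sigma$ with $\sigma\subset S_\kappa(y_\sigma)$. Call $\sigma$ \emph{defective} if its angles are not within $\varepsilon$ of those of any tetrahedron of $\mathcal D$.

Suppose that $d(x,y_\sigma)<1$, that $x$ is typical, and that $b(x)>E+3$. Then
\[
b(y_\sigma)>E+2>\beta(y_\sigma)+\kappa.
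\]
Hence the vertices of $\sigma$ are the targets of four distinct segments within $d(y_\sigma,\I)+\kappa$ of $y_\sigma$. The directions to these segments are $2\delta$-standard. Since $y_\sigma\in J_2$, Lemma \ref{directions}(a) shows that the directions to the vertices are $3\delta$-standard for large $R$. So $\sigma$ is not defective.

For any $x$, the tetrahedra with $d(x,y_\sigma)<1$ have their vertices in $S_3(x)$. By Lemma \ref{packing}(a), there are at most $\nu(D+3)^4$ of them. If $x$ is typical, then $\beta(x)\leq E+1$, and there are at most $\nu(E+4)^4$.

Let $t'$ be the number of defective tetrahedra in $M'$, and let $\omega$ be the volume of a unit ball. Integrate over $x\in M'$ the number of defective $\sigma$ with $d(x,y_\sigma)<1$. By \eqref{smallcusp} and Proposition \ref{transfer},
\[
\omega\,t'\leq\bigl(\nu(E+4)^4\theta+\nu(D+3)^4\theta'\bigr)\Vol(M').
\]
The total number of tetrahedra is at least $\Vol(M')/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron. First choose $\theta$ with $\nu(E+4)^4\theta\leq\varepsilon\omega/(2v_3)$. This determines the decoration and $D$. Then choose $\theta'$ with $\nu(D+3)^4\theta'\leq\varepsilon\omega/(2v_3)$, and finally choose $R$. The proportion of defective tetrahedra is at most $\varepsilon$.\qed

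\section{Consequences}\label{consequences}

Throughout this section, $M$ is a cusped hyperbolic $3$-manifold.

\subsection{Size and edge valences}
Every topological ideal triangulation of a cusped hyperbolic $3$-manifold $M'$ has at least $\Vol(M')/v_3$ tetrahedra \cite{Thurston}. In finite covers, geometric triangulations are asymptotically as small as this bound allows.

\begin{corollary}
For every $\varepsilon>0$, some finite cover $M'$ of $M$ has a geometric ideal triangulation with at most $(1+\varepsilon)\Vol(M')/v_3$ tetrahedra, in which a proportion at least $1-\varepsilon$ of the edges have valence six.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with a small $\delta\leq\pi/21$, and let $t$ be the number of tetrahedra. The volume of a $\delta$-regular tetrahedron tends to $v_3$ as $\delta\to0$, which gives the bound on $t$. Its angles lie in $(2\pi/7,2\pi/5)$, so an edge meeting only such tetrahedra has valence six. There are $t$ edges, and at most $6\delta t$ of them meet other tetrahedra.
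\end{proof}

\subsection{The Bloch invariant}
Let $M$ be orientable, with invariant trace field $k(M)\subset\mathbb C$. This field need not contain $e^{i\pi/3}$.

\begin{corollary}
For every $\varepsilon>0$, a positive integer multiple of the Bloch invariant of $M$ equals $\sum_{j=1}^t[z_j]$ in $\mathcal B(\mathbb C)$, where $z_j\in k(M)$, $\operatorname{Im}z_j>0$, and $|z_j-e^{i\pi/3}|<\varepsilon$ for at least $(1-\varepsilon)t$ indices.
\end{corollary}

\begin{proof}
Take the shape parameters of a triangulation from Theorem \ref{main}. They lie in the invariant trace field, which is unchanged by finite covers \cite{NR}. They represent the Bloch invariant of the cover, which is the degree times that of $M$ \cite{NY}.
\end{proof}

\subsection{Sharpness}
\begin{proposition}\label{sharp}
If a finite cover of $M$ has a geometric ideal triangulation consisting entirely of $(\pi/21)$-regular tetrahedra, then $M$ is commensurable with the figure-eight knot complement.
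\end{proposition}

\begin{proof}
All edges have valence six. Gluing regular ideal tetrahedra in the same pattern therefore gives a hyperbolic structure. It is complete, since the symmetric horospherical cross-sections match. By Mostow--Prasad rigidity, the group of the cover preserves a regular ideal tiling of $\H^3$. Both this group and the figure-eight group have finite index in the symmetry group of that tiling, up to conjugacy.
\end{proof}

\begin{remark}
We do not claim that the triangulations of Theorem \ref{main} are Epstein--Penner decompositions of the covers. We also do not decide whether the girth hypothesis in Theorem \ref{main-3} can be removed when $n\geq4$.
\end{remark}

\end{document}
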